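\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\rH}{\widetilde{\mathcal{H}}}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Khovanov's invariants and the signature]{The support of Khovanov's invariants and the signature of an arbitrary link}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lee showed that the Khovanov homology of a non-split alternating link lies on two lines determined by the signature. We prove that, for every link, each of these lines carries mod $2$ homology of rank at least the determinant, and that they carry all of it exactly when the total rank is twice the determinant. We also extend Lee's support theorem over the integers to two-fold quasi-alternating links, and find infinitely many thin knots outside that class.
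\end{abstract}

\maketitle

\section{Introduction}

In \cite{Lee}, Lee proved that the Khovanov homology of a non-split alternating link $L$ is supported on the lines $j=2i-\sigma(L)\pm1$. Manolescu and Ozsv\'ath \cite{MO} reached the same conclusion over $\Z$ for quasi-alternating links, and Scaduto and Stoffregen \cite{SS} reached it over $\F=\Z/2$ for the larger class of two-fold quasi-alternating links. In general the Turaev genus confines the support to a band of lines \cite{CKS}, and for knots the signature lies in that band \cite{DL}. This does not say that Lee's lines meet the support.

Our main theorem holds for all links. Write $\rH^{i,j}$ for reduced Khovanov homology. Let $\nu(L)$ be the rank, and $\tau(L)$ the order of the torsion subgroup, of the first homology of the double branched cover. If $\det L\neq0$, then $\nu(L)=0$ and $\tau(L)=\det L$.

\begin{thm}\label{thm:main}
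For any oriented link $L$,
\[
\sum_{i,j}\dim\rH^{i,j}(L;\F)\,u^{\,j-2i+\sigma(L)}
=\tau(L)\,(u+u^{-1})^{\nu(L)}+(u+u^{-1})\,Q(u),
\]
where $Q$ is a Laurent polynomial with non-negative integer coefficients. In particular, $\rH(L;\F)$ has dimension at least $\det L$ on the line $j=2i-\sigma(L)$.
\end{thm}

\begin{rmk}
The unknot has its reduced homology at $(0,0)$, and the right-handed trefoil has signature $-2$. Put $\delta=j-2i+\sigma(L)$. A level set of $\delta$ is a \emph{diagonal}, and $\delta=0$ is the \emph{signature diagonal}. Adjacent diagonals differ by $2$. A link is \emph{thin} if $\rH$ lies on one diagonal. Over $\F$, unreduced homology consists of two copies of $\rH$ with $j$ shifted by $\pm1$ \cite{Sh1}, so the signature diagonal corresponds to Lee's two lines.
\end{rmk}

\begin{cor}\label{cor:main}
With coefficients in $\F$, the following hold for every link $L$.
\begin{enumerate}
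\item These are equivalent: $\rH(L)$ lies on the signature diagonal; $L$ is thin; $\dim\rH(L)=\det L$.
\item An occupied diagonal whose two neighbors are empty is the signature diagonal. Hence the support never consists of exactly two non-adjacent diagonals, and it has no gaps if $L$ has a connected diagram of Turaev genus at most $2$.
\item If $L$ is a knot with Rasmussen invariant $s$ over $\F$, the support spans at least $|s+\sigma(L)|/2+1$ diagonals.
\end{enumerate}
\end{cor}

Part (1) is a necessary and sufficient condition for Lee's conclusion over $\F$. Kotelskiy, Watson and Zibrowius \cite[\S1]{KWZ} call a link with $\dim\rH=\det L$ an A-link, and expect all A-links to be thin. Part (1) confirms this over $\F$. They also conjecture that there are no Khovanov exceptional tangles, and show that one would produce a link supported on exactly two non-adjacent diagonals. So part (2) proves that conjecture.

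The proof of Theorem \ref{thm:main} builds a spectral sequence from $\rH(L;\F)$ to the cohomology of a line bundle on an abelian variety, where Mumford's index theorem produces the signature. The closest earlier work is by Daemi \cite{Da}, who used abelian gauge theory to construct a $\delta$-graded spectral sequence from Khovanov homology in characteristic $2$ to plane Floer homology. Ours appears to be an algebraic counterpart of his, and we expect that the absolute gradings in his construction yield another proof of Theorem \ref{thm:main}. Our argument does not use it. The relation between $\delta$ and the signature at the level of parity appears in \cite{Bl}.

Next we turn to integer coefficients. Section \ref{sec:Z} defines \emph{split quasi-alternating} links, which include all two-fold quasi-alternating links.

\begin{thm}\label{thm:Z}
If $L$ is split quasi-alternating, then $\rH(L;\Z)$ is free and lies on the signature diagonal, for any choice of base point.
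\end{thm}

This contains the support statements for links in \cite{Lee}, \cite{MO} and \cite{SS}. Whether the two-fold quasi-alternating links are exactly the thin ones is asked in \cite[\S1]{KWZ}. They are not.

\begin{thm}\label{thm:not}
Infinitely many Montesinos knots are thin over every field but not split quasi-alternating, and hence not two-fold quasi-alternating.
\end{thm}

We do not prove the strongest statement one would want, namely that the occupied diagonals never have gaps. This is the full support conjecture recorded in \cite{KWZ}, of which Corollary \ref{cor:main}(2) is a part. We also do not extend Lee's assertion about the two extreme coefficients.

\section{Black and white coloring and the signature}

Let $D$ be a connected diagram of $L$ on $S^2$, with set of crossings $\I$, and color its regions black and white. The white regions are the $n+1$ vertices of a connected plane graph $\Gamma$ with edge set $\I$. Put $\eta(e)=1$ if the $0$-resolution at $e$ keeps the two white corners apart, and $\eta(e)=-1$ otherwise. This divides $\I$ into $\I_+$ and $\I_-$.

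Orient the edges. Let $B\subset\Z^{\I}$ be the lattice of coboundaries and $Z=B^\perp$ the lattice of cycles. Both are direct summands, and $B\cong\Z^n$. The Goeritz form $G$ is the restriction of $\sum_e\eta(e)t_e^2$ to $B$. It presents the first homology of the double branched cover. Thus $G\cong G'\oplus0$, where the zero block has size $\nu(L)$ and $|\det G'|=\tau(L)$. Let $n_+$ be the number of positive eigenvalues of $G$.

For $S\subset\I$, let $D_S$ be the resolution that joins the white corners exactly at the crossings in $S$. Suppose that the spanning subgraph with edge set $S$ has $a(S)+1$ components and first Betti number $b(S)$. Then $a(S)=n-|S|+b(S)$, and $D_S$ has $a(S)+b(S)+1$ circles. Its number of $1$-resolutions is $h(S)=|S\cap\I_+|+|\I_-\setminus S|$.

\begin{lemma}\label{lemma:grading}
A generator of the reduced complex at $D_S$, with the label $x$ on $r$ of the unmarked circles, has
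\[
\delta=a(S)+b(S)-2r-h(S)+\sign G+|\I_-|=n+\sign G-2m,
\]
where $m=r-b(S)+|S\cap\I_+|$.
\end{lemma}

\begin{proof}
Let $y$ be the number of positive crossings. By the definition of the gradings, $j-2i=a(S)+b(S)-2r-h(S)+y$. Gordon and Litherland \cite[Theorem 6]{GL} show that $\sigma(L)=\sign G-\mu$, where $\mu$ is the sum of $\eta$ over the crossings of type II. These are the positive crossings in $\I_+$ and the negative crossings in $\I_-$, so $\mu=y-|\I_-|$. This gives the first equality, and the second follows by substitution.
\end{proof}

The next lemma is the grading computation of \cite{MO}, allowing determinant zero.

\begin{lemma}\label{lemma:skein}
Let $D_0,D_1$ be the resolutions of $D$ at one crossing $e$. Assume that they are connected and that $\det L=\det L_0+\det L_1$. If $\det L_\epsilon\ne0$, then the $\delta$-grading of the complex of $D_\epsilon$ agrees with the one it inherits as a quotient or subcomplex of the complex of $D$.
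\end{lemma}

\begin{proof}
Color so that $\eta(e)=1$. In a suitable basis, $G$ is obtained from $G_0$ by adding $1$ to the first diagonal entry, and $G_1$ is the complementary minor. So $\det G=\det G_0+\det G_1$, and by hypothesis the two summands do not have opposite signs. If $\det G_0\ne0$, the segment from $G_0$ to $G$ consists of nondegenerate forms, so $\sign G=\sign G_0$. If $\det G_1\neq0$, then $\det G/\det G_1>0$, so $\sign G=\sign G_1+1$. Apply Lemma \ref{lemma:grading}.
\end{proof}

\section{A cube of modules and a line bundle}

We first describe the reduced complex over $\F$ by a property that is easy to recognize. Let $R$ be the exterior algebra on $\F^{\I}/Z\oplus\F^{\I}/B$, where the lattices are reduced mod $2$. Let $\alpha_e$ and $\beta_e$ be the classes of the edge $e$ in the two summands, and put
\[
R_S=R/(\alpha_e\text{ for }e\in S,\ \ \beta_e\text{ for }e\notin S).
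\]
This is an exterior algebra on $a(S)+b(S)$ generators.

\begin{lemma}\label{lemma:cube}
The reduced complex of $D$ over $\F$ is $\bigoplus_SR_S$, with $r$ as the exterior degree. The map on an edge of the cube is the unique nonzero $R$-linear map that raises $r$ by $0$ for a merge, or by $1$ for a split.
\end{lemma}

\begin{proof}
For an arc $p$ of $D$, let $x_p$ be multiplication by $x$ on the circle through $p$. The reduced complex is the quotient by $x_p$ for one marked arc. Let $\alpha_e$ act as $x_p+x_q$ for the two arcs at a black corner of $e$, and let $\beta_e$ act likewise using a white corner. The choice of corner does not matter, since the four operators at $e$ add up to zero.

The $\alpha_e$ around a black region add up to zero, as do the $\beta_e$ around a white region. These relations span $Z$ and $B$ mod $2$, so $R$ acts. At $D_S$, the element $\alpha_e$ acts as zero for $e\in S$, and $\beta_e$ acts as zero for $e\notin S$. Since $D$ is connected, the $\alpha_e$ and $\beta_e$ span all sums $x_p+x_q$. So the space at $D_S$ is a quotient of $R_S$, and it has the same dimension.

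Khovanov's edge maps are nonzero, $R$-linear, and of the stated degrees. Any such map $R_S\to R_{S'}$ is determined by the image of $1$. For a merge, this must be $1$. For a split, $\dim R_{S'}>\dim R_S$, so some generator of the ideal defining $R_S$ has a nonzero image $v$ in $R_{S'}$. The image of $1$ is a nonzero element of degree one killed by $v$, so it equals $v$.
\end{proof}

Fix an elliptic curve $E$ over $\F$, with origin $\theta$. In $E^{\I}=E\otimes\Z^{\I}$ consider the abelian subvariety $A=E\otimes B$ and the line bundle
\[
\cL=\bigotimes_{e\in\I}\mathrm{pr}_e^*\,\cO(-\eta(e)\theta).
\]
We use the following results, which hold in every characteristic.

\begin{thm}[{\cite[\S16]{Mu}}]\label{thm:mumford}
Let $M$ be a line bundle on an abelian variety, and let $\phi_M$ be the associated homomorphism to the dual variety. Then $\chi(M)$ is a polynomial function of the class of $M$, and $\chi(M)^2=\deg\phi_M$. If $\chi(M)\ne0$, then $M$ has cohomology in exactly one degree. For any ample $H$, that degree is the number of positive roots, with multiplicity, of the polynomial $t\mapsto\chi(H^t\otimes M)$.
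\end{thm}

\begin{prop}\label{prop:index}
$\sum_m\dim H^m(A,\cL)\,z^m=\tau(L)\,z^{n_+}(1+z)^{\nu(L)}$.
\end{prop}

\begin{proof}
We may extend scalars to $\overline\F$. Regard $v\in\Z^n$ as a homomorphism $E^n\to E$, and put $F(v)=v^*\cO(\theta)\in\mathrm{Pic}(E^n)$. By the theorem of the cube \cite[\S6]{Mu}, $F(v+w)-F(v)-F(w)$ is biadditive. Also $F(-v)=F(v)$. It follows that $F(v)$ is a linear function of the matrix $vv^T$.

We thus obtain a line bundle $\cL_P$ for each symmetric integer matrix $P$. It is additive in $P$ and compatible with changes of basis, and $\cL|_A=\cL_{-G}$. Under the principal polarization of $E^n$ we have $\phi_{\cL_P}=P$, which has degree $(\det P)^2$. Since $\chi(\cL_P)$ is a polynomial in $P$ with value $1$ at the identity, it equals $\det P$.

Apply Theorem \ref{thm:mumford} on $E^{n-\nu}$ with $H=\cL_{\mathrm{Id}}$. The polynomial $\det(t\,\mathrm{Id}-G')$ has $n_+$ positive roots, so the cohomology of $\cL_{-G'}$ lies in degree $n_+$ and has dimension $\tau(L)$. Finally $\cL_{-G}=\cL_{-G'}\boxtimes\cO_{E^\nu}$, and the K\"unneth formula applies.
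\end{proof}

\section{Proof of the main theorem}

We filter $\cL$ by the cube of resolutions, and then identify the first page of the spectral sequence by means of Lemma \ref{lemma:cube}.

For each crossing, define a map $f_e\colon P_e^0\to P_e^1$ of complexes of vector bundles on $E$.
\begin{itemize}
\item For $e\in\I_+$, it is the inclusion of $\cO$ into $[\cO(-\theta)\to\cO]$, the latter in degrees $-1,0$.
\item For $e\in\I_-$, it is the projection of $[\cO\to\cO(\theta)]$, in degrees $0,1$, onto $\cO$.
\end{itemize}
The total complex of $f_e$, with $P_e^1$ moved up one degree, is quasi-isomorphic to $\cO(-\theta)$ in the first case and to $\cO(\theta)[-1]$ in the second. So the external tensor product of all the $f_e$ is a cube whose total complex is quasi-isomorphic to $\cL[-|\I_-|]$. Index its vertices by resolutions, matching $P_e^\epsilon$ with the $\epsilon$-resolution. The term at $D_S$ is quasi-isomorphic to the structure sheaf of
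\[
E_S=\{z\in E^{\I}: z_e=\theta\text{ for all }e\in S\},
\]
placed in total degree $|S\cap\I_+|+|\I_-|$.

Restrict the cube to $A$, take \v Cech complexes, filter by $h(S)$, and lower all degrees by $|\I_-|$. We obtain a spectral sequence converging to $H^*(A,\cL)$, with first page
\[
\bigoplus_SM_S[-|S\cap\I_+|],\qquad
M_S=H^*\bigl(E^{\I},\,\cO_A\otimes^{\mathbf L}\cO_{E_S}\bigr).
\]
Its first differential is the sum of the maps induced by the $f_e$.

Let $Y=E\otimes(\Z^{\I}/B)$, and let $\pi\colon E^{\I}\to Y$ be the quotient map. It is the projection of a product $A\times Y$, so $\cO_A=\pi^*\cO_0$. The space $H^1(E^{\I},\cO)=\F^{\I}$ acts on each $M_S$ by cup product. The space $\mathrm{Ext}^1_Y(\cO_0,\cO_0)=T_0Y=\F^{\I}/B$ acts through the factor $\pi^*\cO_0$. These actions commute with each other and with the maps induced by the $f_e$. Denote the action of the basis vector $e$ by $\alpha_e$ in the first case and by $\beta_e$ in the second.

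\begin{lemma}\label{lemma:vertex}
These operators make $M_S$ an $R$-module isomorphic to $R_S$, with generator in degree $-b(S)$.
\end{lemma}

\begin{proof}
Write $a=a(S)$ and $b=b(S)$. We have $M_S=H^*(E_S,\mathbf L\pi_S^*\cO_0)$, where $\pi_S$ is the restriction of $\pi$. This homomorphism comes from $\Z^{\I\setminus S}\to\Z^{\I}/B$. The kernel of that map has rank $a$. Its cokernel is the first cohomology of the subgraph $S$, which is free of rank $b$. So, in suitable bases, $\pi_S$ is
\[
E^a\times E^c\to E^c\times E^b,\qquad(z,z')\mapsto(z',0).
\]
Put $A_S=E^a\times0=A\cap E_S$. Then
\begin{equation}\label{eq:formal}
\mathbf L\pi_S^*\cO_0\cong\cO_{A_S}\otimes T,\qquad M_S=H^*(A_S,\cO)\otimes T,
\end{equation}
where $T$ is the tensor product of $b$ copies of $\mathrm{Tor}_*^{\cO_{E,\theta}}(\F,\F)$.

The space $H^1(E^{\I},\cO)$ acts by restriction to $H^1(A_S,\cO)$. This restriction is onto and kills $Z$ and the $\alpha_e$ with $e\in S$. Moreover $H^*(A_S,\cO)$ is the exterior algebra on $H^1(A_S,\cO)$.

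The $\beta_e$ with $e\notin S$ span $T_0E^c$. In the K\"unneth decomposition they act with degree one on the one-dimensional factor $H^*(E^c,\cO_0)$, hence as zero. Over a discrete valuation ring, the generator of $\mathrm{Ext}^1(\F,\F)$ maps $\mathrm{Tor}_1(\F,\F)$ isomorphically onto $\mathrm{Tor}_0(\F,\F)$. So $T$ is free of rank one over the exterior algebra on $T_0E^b$, generated in degree $-b$.

Thus $M_S$ is a cyclic $R_S$-module of dimension $2^{a+b}=\dim R_S$.
\end{proof}

\begin{lemma}\label{lemma:edge}
For $e\notin S$, the map between $M_S$ and $M_{S\cup e}$ induced by $f_e$ is nonzero.
\end{lemma}

\begin{proof}
By \eqref{eq:formal}, the third term in the long exact sequence of this map consists of $2^{b}$ copies of $H^*(A_S,\mathrm{pr}_e^*\cO(-\eta(e)\theta))$. On $A_S$, the map $\mathrm{pr}_e$ is zero if both ends of $e$ lie in one component of the subgraph $S$. Otherwise it is a coordinate projection in a suitable basis. So the third term has dimension $2^{a+b}$ or $2^{a+b-1}$. If the map were zero, that dimension would be $\dim M_S+\dim M_{S\cup e}>2^{a+b}$.
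\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a connected diagram. By Lemma \ref{lemma:vertex}, an element of exterior degree $r$ in $M_S$ has total degree $r-b(S)+|S\cap\I_+|$. This is the number $m$ of Lemma \ref{lemma:grading}. Both the first differential and Khovanov's differential raise $m$ by one, so they change $r$ by the same amount on each edge of the cube. By Lemmas \ref{lemma:cube} and \ref{lemma:edge}, they coincide. The second page is therefore $\rH(L;\F)$, graded by $m$, and
\[
\delta=n+\sign G-2m=\nu(L)-2(m-n_+).
\]
By Proposition \ref{prop:index}, the last page has Poincar\'e polynomial $\tau(L)(u+u^{-1})^{\nu(L)}$ in the grading $\delta$. Each later differential raises $m$ by one, so it cancels pairs of generators on adjacent diagonals. Each such pair contributes $u+u^{-1}$ times a power of $u$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
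If $\nu(L)>0$, then $\det L=0$ and at least two diagonals are occupied, so all three conditions in (1) fail. If $\nu(L)=0$, each of them is equivalent to $Q=0$.

If the diagonal $\delta=d$ is occupied and its neighbors are empty, the coefficients of $u^{d\pm1}$ in $Q$ vanish. So $u^d$ occurs in $(u+u^{-1})^{\nu(L)}$ and $u^{d\pm2}$ do not, which forces $\nu(L)=d=0$. A diagram of Turaev genus at most $2$ confines the support to three consecutive diagonals \cite{CKS}. This proves (2).

For (3), the diagonal $\delta=0$ is occupied, and so is $\delta=s+\sigma(L)$, because $\rH^{0,s}(L;\F)\ne0$.
\end{proof}

\section{Thin links over the integers}\label{sec:Z}

A \emph{grouped link} is a link with a partition of its components into \emph{blocks}. When a crossing is resolved, the blocks that do not pass through it are kept, and all remaining components form one block.

\begin{defn}
Let $\mathcal S$ be the smallest set of grouped links satisfying the following.
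\begin{enumerate}
\item The unknot is in $\mathcal S$.
\item $L\in\mathcal S$ if some sphere disjoint from $L$ separates two components in the same block.
\item $L\in\mathcal S$ if the two resolutions $L_0,L_1$ at a crossing of some diagram are in $\mathcal S$, and $\det L=\det L_0+\det L_1$.
\end{enumerate}
A link is \emph{split quasi-alternating} if it is in $\mathcal S$ when each component is its own block.
\end{defn}

Split links are also admitted into such a recursion in \cite{KK} and \cite{SS}. In \cite{SS}, a link carries an even number of dots, counted mod $2$ on each component and carried along under resolution. Rule (2) is replaced by the requirement that $L$ split into two parts with odd numbers of dots. A link is \emph{two-fold quasi-alternating} if it is generated by these rules when it has no dots.

Any dotted link generated by those rules lies in $\mathcal S$ for every partition whose blocks each carry an even number of dots. Indeed, evenness of the blocks survives resolution, and a splitting into two odd parts must divide a block. So two-fold quasi-alternating links are split quasi-alternating.

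The proof in \cite{SS} adds a combination of the operators $x_p$ to the differential, following Roberts \cite{Ro} and Jaeger \cite{Ja}. Such a combination does not square to zero outside characteristic $2$. Baldwin, Levine and Sarkar \cite{BLS} repair this with exterior coefficients. We use Clifford coefficients, so that split links become acyclic.

Let $\Bbbk$ be an algebraically closed field. Let $(\mathcal C,d)$ be the complex of $D$ over $\Bbbk[t]$ for the Frobenius algebra $\Bbbk[t,x]/(x^2-t)$, with $\Delta(1)=x\otimes1+1\otimes x$ (see \cite{Lee2,BN}). The operators $x_p$ commute with $d$ and with each other, and $x_p^2=t$. For any $p$, the complex $\mathcal C$ is free over $\Bbbk[x_p]$, and $\mathcal C/x_p$ is the reduced complex. Grade $\mathcal C$ so that this quotient has its $\delta$-grading. Then $d$ and $x_p$ have degree $-2$.

Suppose $p$ and $q$ are opposite arcs at a crossing. Let $\psi$ be the sum of the reversed edge maps at that crossing, with the signs of the original edges. Then
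\begin{equation}\label{eq:slide}
d\psi+\psi d=x_p+x_q,\qquad\psi^2=0,\qquad x_p\psi=x_q\psi,
\end{equation}
and $\psi$ commutes with all the operators $x_{p'}$. Indeed, $\psi$ anticommutes with the edges in other directions, a saddle followed by its reverse is $x_p+x_q$, and the saddle connects $p$ to $q$.

Choose points $p_1,\dots,p_N$ on $D$ with weights $c_1,\dots,c_N\in\Bbbk$ of sum zero. Let $\mathrm{Cl}$ be the algebra on anticommuting generators $\gamma_1,\dots,\gamma_N$ of degree zero with $\gamma_k^2=c_k$. On $\mathcal M=\mathcal C\otimes\mathrm{Cl}$ put $g_k=(-1)^i\otimes\gamma_k$, where $i$ is the homological degree, and
\[
\partial=d+\sum_kx_{p_k}g_k .
\]
The $g_k$ anticommute with $d$, with $\psi$, and with each other. Hence $\partial^2=t\sum c_k=0$. Let $J$ be the smallest interval, possibly empty, containing the degrees in which $\mathcal M/x_p$ has homology. Write $c(K)$ for the total weight on a part $K$ of the link.

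\begin{prop}\label{prop:J}
The interval $J=J(L,c)$ depends only on $L$ and on the numbers $c(K)$ for the components $K$. If these all vanish, it is the interval spanned by the support of $\rH(L;\Bbbk)$.
\end{prop}

\begin{proof}
\emph{Moving a weight.} Let $p_k=p$, and let $q$ be opposite to $p$ at a crossing. Let $\partial'$ be $\partial$ with $x_pg_k$ replaced by $-x_qg_k$. The operator $g_k\psi$ has degree zero and square zero, and it commutes with $x_{p_l}g_l$ for $l\neq k$. By \eqref{eq:slide},
\[
\partial(1+g_k\psi)-(1+g_k\psi)\partial'
=-g_k(d\psi+\psi d)+(x_p+x_q)g_k+c_k(x_p-x_q)\psi=0 .
\]
The automorphism $\gamma_k\mapsto-\gamma_k$ removes the sign in $\partial'$. So moving a weight along its component changes $\mathcal M$ by an isomorphism that commutes with all multiplication operators.

\emph{Moving the base point.} Over $\Bbbk[x]$, with $x=x_p$, the graded free complex $\mathcal M$ is homotopy equivalent to a sum of shifted copies of $\Bbbk[x]$ and of $\Bbbk[x]\xrightarrow{x^l}\Bbbk[x]$ with $l\ge1$. For each summand, if the homology mod $x$ has support $\Sigma$, then the homology mod $x^2$ has support $\Sigma\cup(\Sigma-2)$. Thus $J$ is determined by $\mathcal M/t$, which does not depend on $p$.

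\emph{Replacing weights.} Put the base point on a component $K$, and move all weights on $K$ next to it. Their terms in $\partial$ vanish mod $x_p$. So $\mathcal M/x_p$ is a direct sum of copies of the complex formed from the other weights alone. Hence the weights on $K$ may be replaced by any others with the same sum, or removed if that sum is zero.

\emph{Reidemeister moves.} Move the weights and the base point out of the disk in which the move occurs. The homotopy equivalences of \cite{BN} and their homotopies are local, so they commute with the $x_{p_k}$ and $x_p$. The equivalences commute with the $g_k$, and the homotopies anticommute with them. They therefore remain equivalences for $\partial$.
\end{proof}

\begin{lemma}\label{lemma:split}
If $L$ is the split union of nonempty links $L'$ and $L''$, and $c(L')\ne0$, then $J(L,c)$ is empty.
\end{lemma}

\begin{proof}
Take a split diagram with base point on $L''$, and filter $\mathcal M/x_p$ by $i$. At a fixed resolution the differential is $\sum_Cx_Cg_C$. Here $C$ runs over the circles, and $g_C$ is the sum of the $g_k$ on $C$, so that $g_C^2=c(C)$. Some circle $C$ coming from $L'$ has $c(C)\neq0$. Let $\kappa$ send $x\mapsto1$ and $1\mapsto0$ on its tensor factor. The anticommutator of $g_C\kappa$ with the differential is $c(C)$. So every resolution contributes an acyclic complex.
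\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Z}]
For a grouped link $L$, let $W(L)$ be the space of weights on the components that have sum zero on each block. We claim that for $L\in\mathcal S$ and all $c$ in a nonempty Zariski open subset of $W(L)$, the interval $J(L,c)$ is contained in $\{0\}$, and is empty if $\det L=0$.

This is clear for rule (1). For rule (2), the function $c(L')$ is not identically zero on $W(L)$, and Lemma \ref{lemma:split} applies.

For rule (3), use second Reidemeister moves away from the crossing to make $D$, $D_0$ and $D_1$ connected. Put a point on every arc of $D$, and let $W$ be the space of weights on these points with sum zero on each block of $L$. The linear maps from $W$ to $W(L)$, $W(L_0)$ and $W(L_1)$ are onto. (If two blocks are united, the merged component contains arcs from both.) So, on a nonempty open subset of $W$, the claim holds for both $L_0$ and $L_1$. The complex $\mathcal M/x_p$ of $D$ is an extension of those of $D_0$ and $D_1$. A resolution of determinant zero contributes no homology. By Lemma \ref{lemma:skein}, any other resolution contributes only in degree $0$. A linear surjection is an open map, so the claim follows for $L$.

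If each component is its own block, then $W(L)=0$. By Proposition \ref{prop:J}, $\rH(L;\Bbbk)$ lies on $\delta=0$ in every characteristic. Torsion in $\rH(L;\Z)$ would occupy two diagonals over some finite field. So $\rH(L;\Z)$ is free, and it lies on $\delta=0$.
\end{proof}

\section{Thin knots that are not two-fold quasi-alternating}

The obstruction comes from odd Khovanov homology \cite{ORS}.

\begin{prop}\label{prop:odd}
If $K$ is a split quasi-alternating knot and the prime $\ell$ does not divide $\det K$, then the reduced odd Khovanov homology of $K$ over $\Z/\ell$ is thin.
\end{prop}

\begin{proof}
Work over the algebraic closure $\Bbbk$ of $\Z/\ell$ with the unreduced odd complex. Its homology is two copies of the reduced homology, shifted by $\pm1$ \cite{ORS}. A resolution carries the exterior algebra on its circles, and $x_p$ now denotes the circle through the arc $p$. Up to sign, a merge is the quotient map and a split is multiplication by the difference of the new circles.

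Let $w=\sum w_p\,p$ be a combination of arcs with $\sum w_p=0$. Let $\omega_w$ act at a resolution as left multiplication by $(-1)^{\mu}\sum w_px_p$, where $\mu$ is the number of merges on a path from the initial vertex of the cube. Then $d+\omega_w$ is a differential. Call its homology $H(D,w)$. This complex is due to Manion \cite{Ma}. We prove directly the rule for moving weights that we need. It is weaker than the one stated there, and agrees with the module structure of \cite{MW}.

\emph{Step 1: moving weights.} Let $p,q$ and $p',q'$ be the two pairs of opposite arcs at a crossing $e$. Then $\omega_{p+q-p'-q'}=0$. We show that adding a multiple of $p-q$ to $w$ does not change $H(D,w)$. Here $p,q$ is either the over-strand at every crossing or the under-strand at every crossing.

Put $\omega=\omega_{p-q}$. On each edge of the cube in direction $e$, let $\psi$ be the reversed edge map, signed so that $d_e\psi-\psi d_e=\omega$. This is possible because, at the end with two circles, merging and splitting is multiplication by $\pm(x_p-x_q)$, while at the other end both sides vanish. We have $\psi^2=\psi\omega=0$, and $\psi$ commutes with every $\omega_w$. If $\psi$ also commutes with the edge maps $d'$ in the other directions, then conjugation by $1+\lambda\psi$ adds $\lambda\omega$ to the differential, as required.

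Consider a face with vertices $00,01,10,11$, the first digit referring to $e$. Over $\Z$, the maps $d'\psi$ and $\psi d'$ from $10$ to $01$ agree up to sign. Since $d'$ anticommutes with $d_e$ and $\omega$, their difference $\rho$ satisfies $d_e\rho=\rho d_e=0$. Suppose $\rho\ne0$. Then $\rho=2d'\psi=-2\psi d'$, so $\omega d'=0$ on both edges in the second direction. At exactly one of $01$ and $11$, the arcs $p$ and $q$ lie on different circles. The map $d'$ into that vertex must be the split creating those two circles.

If that vertex is $11$, then $d'\psi$ splits a circle and merges the two pieces, so it is zero, a contradiction. If it is $01$, the face is a ladybug: one circle with two interlaced surgery arcs. On a ladybug, replacing $p,q$ by $p',q'$ changes the relative sign of $\psi$ on its two edges, since one is a merge and the other a split. So $\rho=0$ for exactly one of the two strands.

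All ladybugs with a distinguished surgery arc are equivalent under orientation-preserving homeomorphisms of $S^2$. The sign rule of \cite{ORS} on such a face depends only on its configuration with arrows. Reversing an arrow switches that rule and also the sign of one split, which leaves $\rho$ unchanged. So the good strand is the over-strand for all ladybugs, or the under-strand for all. This completes Step 1.

The relations $p=q$ and $p+q=p'+q'$ present the Fox coloring module of $D$ or of its mirror image. For $K$, this module is one-dimensional over $\Bbbk$, since $\ell\nmid\det K$. So every $w$ is equivalent to $0$, and $H(D,w)$ is the odd homology of $K$.

\emph{Step 2: invariance.} For a Reidemeister move, Step 1 lets us remove the weights from the arcs inside its disk. The homotopy equivalence of odd complexes is built from merges, splits, births and deaths in that disk \cite{P1}. A component of it that changes exterior degree by $r$ commutes with multiplication by an outside circle up to $(-1)^r$. The equivalence preserves the bigrading, so the signs $(-1)^\mu$ cancel this, up to one overall sign. That sign is harmless, as $d+\omega_w$ and $d-\omega_w$ have isomorphic homology. Filtering by $j$, we get an isomorphism of the groups $H(D,w)$.

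Hence the minimum over $w$ of $\dim H(D,w)$, in each degree $j-2i+\sigma$, is a link invariant. By semicontinuity, these minima are attained together on a nonempty Zariski open set of weights.

\emph{Step 3: induction.} For a split diagram and generic $w$, the element $\sum w_px_p$ is nonzero at every resolution, so $H(D,w)=0$. For rule (3), the weights on $D$ surject onto those on $D_0$ and on $D_1$. As in the proof of Theorem \ref{thm:Z}, Lemma \ref{lemma:skein} now shows that generic homology of a link in $\mathcal S$ lies in degrees $\pm1$, and vanishes if the determinant does. Apply this to $K$.
\end{proof}

For $k,l\ge1$, define a signed plane graph $\Gamma_{k,l}$ as follows. Join vertices $v_1$ and $v_2$ by two paths of edges in $\I_+$, of lengths $3$ and $k$. Join $v_2$ and $v_3$ by $l$ parallel edges in $\I_+$. Join $v_1$ and $v_3$ by a path of three edges in $\I_-$. The corresponding link $L_{k,l}$ is the Montesinos link with tangles $1/3$, $1/k$ and $-l/(3l-1)$.

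For this graph, and its connected minors obtained by deleting and contracting edges of $\I_+$, write $H^s$ for reduced homology in degree $m=n-2+s$. In both the even and the odd theory, homology is computed by a complex with one generator for each spanning tree $T$, in degree $m=|T\cap\I_+|$ \cite{CK,Lo}. A spanning tree contains two or three edges of $\I_-$, so only $H^0$ and $H^{-1}$ occur. Counting trees gives $\chi=\dim H^0-\dim H^{-1}$, and $|\chi|$ is the determinant. In particular,
\[
\chi(\Gamma_{k,l})=3l(k+3)-(3kl+k+3)=9l-k-3 .
\]
For $e\in\I_+$ neither a loop nor a bridge, resolving $e$ gives the exact sequence
\begin{equation}\label{eq:les}
0\to H^{-1}(\Gamma/e)\to H^{-1}(\Gamma)\to H^{-1}(\Gamma-e)\to H^0(\Gamma/e)\to H^0(\Gamma).
\end{equation}

\begin{prop}\label{prop:family}
If $l\ge k$, then $L_{k,l}$ is thin in the even theory over every field.
\end{prop}

\begin{proof}
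We show that $H^{-1}(\Gamma_{k,l})=0$, by induction on $k$. For $k=1$ the link is two-bridge with $\chi>0$, so this holds by Theorem \ref{thm:Z}.

Let $k\ge2$ and $\Gamma=\Gamma_{k,l}$. Take an edge $e$ in the path of length $k$, and one of the parallel edges $f$. We need four facts.
\begin{itemize}
\item $\Gamma/e=\Gamma_{k-1,l}$ and $\Gamma/e-f=\Gamma_{k-1,l-1}$ have $H^{-1}=0$, by induction.
\item $\Gamma-e$ is an unknot, since the two paths of length $3$ cancel. It has $\chi=-1$, so $\dim H^{-1}=1$.
\item $\Gamma/f-e$ is a two-component unlink, so $\dim H^{-1}=1$.
\item $\Gamma/f$ is the pretzel knot $P(3,k,-3)$, with $\chi=9$. Resolving $e$ gives $P(3,k-1,-3)$ and an unlink, and $P(3,0,-3)$ is alternating. So this knot is split quasi-alternating, and $H^{-1}=0$.
\end{itemize}
The inclusion of the complex of $\Gamma/f$ into that of $\Gamma$ gives a square that commutes up to sign:
\[
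\begin{array}{ccc}
H^{-1}(\Gamma/f-e)&\longrightarrow&H^0(\Gamma/f/e)\\
\downarrow&&\downarrow\\
H^{-1}(\Gamma-e)&\longrightarrow&H^0(\Gamma/e).
\end{array}
\]
By \eqref{eq:les}, the top map is injective because $H^{-1}(\Gamma/f)=0$. The right map is injective because $H^{-1}(\Gamma/e-f)=0$. Both spaces on the left are one-dimensional, so the bottom map is injective. Since $H^{-1}(\Gamma/e)=0$, the sequence \eqref{eq:les} gives $H^{-1}(\Gamma)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:not}]
For even $l\ge4$, the link $L_{4,l}$ has odd determinant $9l-7$, so it is a knot, and these knots are distinct. They are thin over every field by Proposition \ref{prop:family}.

We now use one published computer calculation: the integral reduced odd homology of $10_{140}=P(3,4,-3)$ is not thin \cite{Sh2} (see also \cite[\S1]{SS}). By duality \cite{P2}, the same holds for its mirror image. So there is a prime $\ell$ for which $H^{-1}(\Gamma_{4,l}/f)\ne0$ in the odd theory over $\Z/\ell$, and this group does not depend on $l$. By \eqref{eq:les}, $H^{-1}(\Gamma_{4,l})\neq0$ in that theory. Also $H^0(\Gamma_{4,l})\neq0$, because $\chi>0$.

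There are infinitely many even $l\geq4$ with $\ell\nmid9l-7$. For these, Proposition \ref{prop:odd} shows that $L_{4,l}$ is not split quasi-alternating.
\end{proof}

\end{document}
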